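\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\eqd}{\mathrel{\overset{\rm d}{=}}}

\begin{document}

\title{\Large\bf A Selberg integral for the unit disk, and the exact law\\
of a two-dimensional multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The eigenvalues of a truncated unitary matrix form a planar Coulomb gas at inverse temperature $\beta=2$. We show that the Coulomb gas in the unit disk with image charges of strength $-1/2$ has a partition function given by a product of gamma functions, for every number of particles and throughout its range of stability $0<\beta<4$. The Jack polynomials are orthogonal with respect to its Boltzmann weight, with explicit norms. By extending the underlying identities to a negative number of particles, we determine the law of the total mass of the associated two-dimensional Gaussian multiplicative chaos, at all subcritical couplings and at criticality. This is a planar counterpart of the Fyodorov--Bouchaud formula. As a consequence, the centred maximum of the corresponding lattice field converges to a sum of four independent log-gamma variables.
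\end{abstract}

\section{Introduction}
Remove a row and the corresponding column from a Haar distributed element of $U(N+1)$. The eigenvalues of what remains lie in the unit disk $\D$, with density proportional to $|\Delta(z)|^2$, where $\Delta(z)=\prod_{i<j}(z_i-z_j)$ \cite{ZS}. As $N\to\infty$ they converge to the zeros of the complex Kac series \cite{PV,Kr}. Forrester and Ipsen \cite{FI} extended this correspondence to rank 1 multiplicative perturbations, for which the same density is conditioned on the value of $\prod_i|z_i|$. These eigenvalue densities are Boltzmann weights of planar Coulomb gases, and their exact analysis relies on the inverse temperature being $\beta=2$.

On a line or a circle, general $\beta$ is accessible through the Selberg integral and the Jack polynomials \cite{Fo,FW}. In the plane there is a substantial asymptotic theory (see \cite{Se}, and \cite{BoL} for recent progress), but there are few exact formulas. The complex Selberg integral of Dotsenko--Fateev and Aomoto \cite{DF,Ao,Ne} converges only when $(N-1)\beta<2$, and so does not describe a large system at fixed temperature. The truncated circular ensembles of Killip and Kozhan \cite{KK} have a continuous parameter, but it controls the strength of image charges, and the exponent of $|\Delta|$ remains 2.

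Here we exhibit a planar gas which is exactly solvable, in the sense of the Selberg integral, for all $N$ and a continuum of temperatures. Its Boltzmann weight is
\begin{equation}\label{w}
w(z)=|\Delta(z)|^{4\theta}\prod_{i,j=1}^N(1-z_i\bar z_j)^{-\theta},\qquad z\in\D^N,\quad \theta=\beta/4 .
\end{equation}
This corresponds to the pair potential
\begin{equation}\label{C}
C(z,y)=-\log|z-y|+\tfrac12\log|1-z\bar y|,
\end{equation}
together with the energy of each charge due to its own image. It describes unit charges in a disk whose exterior has three times the dielectric constant of the interior. The weight is integrable for $0<\beta<4$, while for $\beta\ge4$ the charges collapse onto the wall. At $\beta=2$ it is the eigenvalue density of a truncated COE matrix \cite{KK}.

In Theorem \ref{T1} we prove that the Jack polynomials are orthogonal with respect to (\ref{w}). From this we obtain, in Theorem \ref{T2},
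\begin{multline}\label{Sel}
\int_{\D^N}w(z)\prod_{i=1}^N(1-z_i)^a(1-\bar z_i)^b\,d^2z_i\\
=\pi^N\prod_{j=0}^{N-1}
\frac{\Gamma(1-\theta)\,\Gamma(1+(j+1)\theta)\,\Gamma(2+a+b+(j-1)\theta)}
{\Gamma(1+\theta)\,\Gamma(2+a+(j-1)\theta)\,\Gamma(2+b+(j-1)\theta)},
\end{multline}
as well as the law of the product $\prod_i|z_i|$ which is held fixed in \cite{FI}.

A second use of the Selberg integral comes from negative $\beta$, where it gives moments of Gaussian multiplicative chaos. In this way Fyodorov and Bouchaud \cite{FB} predicted the law of the total mass of the chaos on the circle, and of the maximum of the underlying field. The law of the mass was proved by Remy \cite{Re}, and its analogue on an interval by Remy and Zhu \cite{RZ}. In two dimensions, Liouville theory gives particular moments \cite{KRV}, and the law of the area for fields reweighted and rescaled by their boundary length \cite{AG,ARS}. There are also predictions for a field in a logarithmic confining potential \cite{CLRS,CFL}. We know of no earlier closed form for the law of the total mass, or the limiting law of the maximum, of a log-correlated Gaussian field on a two-dimensional domain.

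We obtain both for the free field with covariance (\ref{C}). Theorem \ref{T3} gives the law of the total mass for every $\gamma\in(0,2)$ as an explicit product of independent variables. Theorem \ref{T4} treats $\gamma=2$, and shows that the centred maximum of a lattice version of the field converges in law to
\begin{equation}\label{max}
c_*-\tfrac12\log(G_1'G_1G_2G_3).
\end{equation}
Here $c_*$ is a constant. Throughout, $G_k$ and $G_k'$ denote independent gamma variables with density $x^{k-1}e^{-x}/\Gamma(k)$.

Several of the ideas used have precedents. If $z_i$ and $1/\bar z_i$ are regarded as independent variables, then (\ref{w}) has the interaction of the $\mathfrak{sl}_3$ Selberg integrals of Tarasov--Varchenko and Warnaar \cite{TV,Wa}, which are taken over different, real, chains. The kernel identity in Proposition \ref{P1} is a known property of the Cauchy kernel for Jack polynomials \cite{St,Ma}, and the norms in Theorem \ref{T1} have the form found by Faraut and Kor\'anyi \cite{FK} for bounded symmetric domains. Obtaining a shift equation for the chaos from a differential equation in an auxiliary insertion is the strategy of \cite{KRV,Re,RZ}.

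\section{The Coulomb gas in the disk with image charges $-1/2$}
\subsection{Integration by parts}
Write $\partial_i=\partial/\partial z_i$, $\sigma_\pm=\sum_i z_i^{\pm1}$, and
$$
\nu_0=1+(N-1)\theta,\qquad \nu=\nu_0+1-\theta,\qquad x_{ij}=\frac{z_i\bar z_j}{1-z_i\bar z_j}.
$$
We use the operators
$$
H=\sum_i(z_i^2\partial_i^2+2z_i\partial_i)+2\theta\sum_{i\ne j}\frac{z_i^2}{z_i-z_j}\partial_i,\qquad
L_-=\sum_i\partial_i,\qquad L_+^{(c)}=\sum_iz_i^2\partial_i+c\,\sigma_+ .
$$
Since $H\sigma_+=2\nu_0\sigma_+$ and $H\sigma_-=0$, the product rule gives
\begin{equation}\label{comm}
H(\sigma_+f)=\sigma_+Hf+2L_+^{(\nu_0)}f,\qquad H(\sigma_-f)=\sigma_-Hf-2L_-f .
\end{equation}

\begin{prop}\label{P1}
Let $\theta$ be real, let $f,g$ be holomorphic, and put $D_i=z_i^2\partial_i-\theta z_i\sum_jx_{ij}$. At configurations of distinct points of $\D$,
\begin{align}
w\big(L_-f\,\bar g-f\,\overline{L_+^{(\nu)}g}\,\big)
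&=\sum_i\big[\partial_i(wf\bar g)-\bar\partial_i(w\bar z_i^2f\bar g)\big],\label{d1}\\
w\big(Hf\,\bar g-f\,\overline{Hg}\big)
&=\sum_i\big[\partial_i(w\,D_if\,\bar g)-\bar\partial_i(wf\,\overline{D_ig})\big].\label{d2}
\end{align}
\end{prop}

\begin{proof}
Write $w=|\Delta|^{4\theta}\Pi$. The operator $\sum_i(\partial_i-\bar z_i^2\bar\partial_i)$ sends $\log|\Delta|^{4\theta}$ to $-2\theta(N-1)\bar\sigma_+$ and $\log\Pi$ to $\theta N\bar\sigma_+$. As $\nu=2+2\theta(N-1)-\theta N$, this proves (\ref{d1}).

Next, $H=|\Delta|^{-4\theta}\sum_i\partial_i|\Delta|^{4\theta}z_i^2\partial_i$ and $\Pi D_if=z_i^2(\Pi\partial_if-f\partial_i\Pi)$. Hence
$$
\sum_i\partial_i(wD_if)=w\,(Hf-f\,\Pi^{-1}H\Pi),
$$
and (\ref{d2}) follows if $\Pi^{-1}H\Pi$ is real. Using $z_i\partial_i\log\Pi=\theta\sum_jx_{ij}$ and
\begin{equation}\label{dd}
\frac{z_ix_{il}-z_jx_{jl}}{z_i-z_j}=x_{il}+x_{jl}+x_{il}x_{jl},
\end{equation}
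we find
$$
\frac{H\Pi}{\Pi}=2\theta\nu_0\sum_{i,j}x_{ij}+\theta(1-\theta)\sum_{i,j}x_{ij}^2
+\theta^2\sum_i\Big(\sum_jx_{ij}\Big)^2+\theta^2\sum_j\Big(\sum_ix_{ij}\Big)^2 .
$$
This is real because $\bar x_{ij}=x_{ji}$.
\end{proof}

The equality of the last two coefficients in this formula is what singles out the image strength $-1/2$.

To integrate these identities we must control the wall. Let $0\le\chi_\epsilon\le1$ be smooth, equal to 1 on $[0,1-2\epsilon]$ and to 0 on $[1-\epsilon,1]$, with $|\chi_\epsilon'|\le C/\epsilon$. Put
$$
\chi=\prod_i\chi_\epsilon(|z_i|^2),\qquad A_\epsilon=\{z\in\D:1-|z|^2\le2\epsilon\}.
$$
Both identities have the form $wR=\sum_i[\partial_i(wV_i)-\bar\partial_i(wV_i')]$, and therefore
\begin{equation}\label{cut}
\chi w\Big(R+\sum_i\frac{\chi_\epsilon'}{\chi_\epsilon}(|z_i|^2)J_i\Big)
=\sum_i\big[\partial_i(\chi wV_i)-\bar\partial_i(\chi wV_i')\big],\qquad J_i=\bar z_iV_i-z_iV_i' .
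\end{equation}
For (\ref{d1}) we have $J_i=\bar z_i(1-|z_i|^2)f\bar g$, and for (\ref{d2})
\begin{equation}\label{J}
J_i=|z_i|^2\Big(z_i\partial_if\,\bar g-f\,\overline{z_i\partial_ig}-\theta f\bar g\sum_{j\ne i}(x_{ij}-x_{ji})\Big).
\end{equation}
The most singular term, $x_{ii}$, has cancelled in (\ref{J}).

Define $\langle f,g\rangle=\int_{\D^N}f\bar g\,w\prod_id^2z_i$.

\begin{prop}\label{P2}
For $-1/N<\theta<1$ and symmetric polynomials $f,g$,
$$
\langle L_-f,g\rangle=\langle f,L_+^{(\nu)}g\rangle,\qquad \langle Hf,g\rangle=\langle f,Hg\rangle .
$$
\end{prop}

\begin{proof}
For $\theta\ge0$, the inequality $|z_i-z_j|\le|1-z_i\bar z_j|$ gives $w\le C\prod_i(1-|z_i|^2)^{-\theta}$. For $\theta\le0$, the arithmetic--geometric mean inequality gives $w\le C\sum_i\prod_{j\ne i}|z_i-z_j|^{2N\theta}$. The operators preserve symmetric polynomials and depend polynomially on $\theta$. Each side of the two identities thus extends holomorphically to $-1/N<\operatorname{Re}\theta<1$, and it suffices to treat $\theta<0$ close to zero.

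For such $\theta$, H\"older's inequality shows that $|\Delta|^{4\theta}/|z_i-z_j|$ is integrable in the variables other than $z_i$, uniformly in $z_i$. The diagonals have real codimension two, so $\chi wV_i$ and $\chi wV_i'$ are compactly supported functions in $W^{1,1}$. The right side of (\ref{cut}) therefore integrates to zero. For $z_i\in A_\epsilon$ we have
$$
\Pi\le C\epsilon^{|\theta|},\qquad |J_i|\le C\Big(1+\sum_{j\ne i}|z_i-z_j|^{-1}\Big).
$$
The terms containing $\chi_\epsilon'$ thus contribute $O(\epsilon^{|\theta|})$, and letting $\epsilon\to0$ gives $\int wR=0$.
\end{proof}

\subsection{Orthogonality of the Jack polynomials}
Let $0<\theta<1$, and let $P_\lambda$ be the monic Jack polynomial in $N$ variables with parameter $\alpha=1/\theta$. Write $\mu\nearrow\lambda$ if $\lambda$ is obtained from $\mu$ by adding a box. We use the following standard facts; see \cite[Ch.~VI]{Ma} and \cite[Ch.~12]{Fo}.
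\begin{enumerate}
\item[(i)] $HP_\lambda=E_\lambda P_\lambda$, where $E_\lambda=\sum_i\lambda_i(\lambda_i+1+2\theta(N-i))$.
\item[(ii)] $\sigma_+P_\mu=\sum_{\lambda:\,\mu\nearrow\lambda}c_{\lambda\mu}P_\lambda$ with $c_{\lambda\mu}>0$. Also $P_{(1^k)}$ is the $k$-th elementary symmetric polynomial, and $P_{\lambda+(s^N)}=(z_1\cdots z_N)^sP_\lambda$.
\item[(iii)] The $P_\lambda$ are orthogonal for $(f,g)=\int f\bar g\,|\Delta|^{2\theta}$, the integral being over the torus $|z_i|=1$ with normalised Haar measure. Moreover $(1,1)=\Gamma(1+N\theta)/\Gamma(1+\theta)^N$.
\end{enumerate}

\begin{thm}\label{T1}
Let $0<\theta<1$, and let $\mathrm B$ denote the Euler beta function. For all partitions $\lambda,\mu$ with at most $N$ parts,
\begin{equation}\label{orth}
\langle P_\lambda,P_\mu\rangle=\delta_{\lambda\mu}\,(P_\lambda,P_\lambda)\prod_{i=1}^N\pi\,\mathrm B\big(\lambda_i+\theta(N-i)+1,\,1-\theta\big).
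\end{equation}
\end{thm}

\begin{proof}
If $\mu\nearrow\lambda$ with the new box in row $i$, put
$$
d_{\lambda\mu}=\tfrac12(E_\lambda-E_\mu)=\lambda_i+\theta(N-i).
$$
For fixed $\mu$ these numbers are positive and distinct. By (\ref{comm}), (i) and (ii),
\begin{equation}\label{up}
L_+^{(\nu_0)}P_\mu=\sum_{\lambda:\,\mu\nearrow\lambda}d_{\lambda\mu}c_{\lambda\mu}P_\lambda,\qquad
L_+^{(\nu)}P_\mu=\sum_{\lambda:\,\mu\nearrow\lambda}(d_{\lambda\mu}+1-\theta)c_{\lambda\mu}P_\lambda .
\end{equation}
Integration by parts on the torus gives $(L_-f,g)=(f,L_+^{(\nu_0)}g)$. Consequently
\begin{equation}\label{down}
L_-P_\lambda=\sum_{\mu:\,\mu\nearrow\lambda}d_{\lambda\mu}c_{\lambda\mu}\frac{(P_\lambda,P_\lambda)}{(P_\mu,P_\mu)}P_\mu .
\end{equation}

We first show that $\langle P_\lambda,P_\tau\rangle=0$ for $\lambda\ne\tau$. If the degrees differ this follows from rotation invariance, and if $E_\lambda\ne E_\tau$ it follows from Proposition \ref{P2}. In the remaining case we use induction on the degree. Choose $\mu\nearrow\lambda$. The partitions obtained from $\mu$ by adding a box have distinct eigenvalues, so $\tau$ is not one of them, and $\lambda$ is the only one with eigenvalue $E_\tau$. Hence
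$$
(d_{\lambda\mu}+1-\theta)c_{\lambda\mu}\langle P_\lambda,P_\tau\rangle
=\langle L_+^{(\nu)}P_\mu,P_\tau\rangle=\langle P_\mu,L_-P_\tau\rangle=0,
$$
by (\ref{down}) and the induction hypothesis.

The same calculation with $\tau=\lambda$ shows that $r_\lambda=\langle P_\lambda,P_\lambda\rangle/(P_\lambda,P_\lambda)$ satisfies
$$
r_\lambda/r_\mu=d_{\lambda\mu}/(d_{\lambda\mu}+1-\theta).
$$
This proves (\ref{orth}) up to a factor independent of $\lambda$. To find the factor take $\lambda=(s^N)$, and write
$$
w=\prod_i(1-|z_i|^2)^{-\theta}\prod_{i<j}\Big(\frac{|z_i-z_j|^2}{|1-z_i\bar z_j|}\Big)^{2\theta}.
$$
The second product extends continuously to the closed polydisk, and equals $|\Delta|^{2\theta}$ on the torus. As $s\to\infty$, the probability measure proportional to $|z|^{2s}(1-|z|^2)^{-\theta}d^2z$ tends to the uniform measure on the circle. Thus $r_{(s^N)}\sim(\pi\mathrm B(s+1,1-\theta))^N$, and the factor is 1.
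\end{proof}

\subsection{The partition function}
\begin{thm}\label{T2}
Let $0<\theta<1$ and $N\ge1$. Then (\ref{Sel}) holds for all $a,b\ge0$. For $s>-1$,
\begin{equation}\label{Zs}
\int_{\D^N}w(z)\prod_{i=1}^N|z_i|^{2s}\,d^2z_i
=\frac{\Gamma(1+N\theta)}{\Gamma(1+\theta)^N}\prod_{j=0}^{N-1}\pi\,\mathrm B(s+1+j\theta,1-\theta).
\end{equation}
Under the probability measure proportional to $w$, the variable $\prod_i|z_i|^2$ is distributed as a product of independent $\mathrm{Beta}(1+j\theta,1-\theta)$ variables, $j=0,\dots,N-1$.
\end{thm}

\begin{proof}
For integers $s\ge0$, (\ref{Zs}) is the case $\lambda=\mu=(s^N)$ of (\ref{orth}). A bounded variable is determined by its moments, which gives the last assertion and then (\ref{Zs}) for all $s>-1$.

For (\ref{Sel}), let $C_\lambda$ be the multiple of $P_\lambda$ such that $\sum_{|\lambda|=k}C_\lambda=\sigma_+^k$. Put $[c]_\lambda=\prod_i(c-\theta(i-1))_{\lambda_i}$, with $(c)_k$ the rising factorial. The binomial theorem and the norm formula on the torus \cite[Ch.~12]{Fo} read
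$$
\prod_i(1-rz_i)^a=\sum_\lambda[-a]_\lambda\frac{r^{|\lambda|}C_\lambda(z)}{|\lambda|!},\qquad
\frac{(C_\lambda,C_\lambda)}{(1,1)}=\frac{|\lambda|!\,C_\lambda(1^N)}{[\nu_0]_\lambda},
$$
where the series converges uniformly on $\D^N$ for $0<r<1$. By (\ref{orth}), the norm formula holds for $\langle\cdot,\cdot\rangle$ with $\nu$ in place of $\nu_0$. Apply Parseval's identity and let $r\to1$, using monotone convergence for $a=b$ and then the Cauchy--Schwarz inequality in general. The left side of (\ref{Sel}) becomes
$$
\langle1,1\rangle\sum_\lambda\frac{[-a]_\lambda[-b]_\lambda}{[\nu]_\lambda}\frac{C_\lambda(1^N)}{|\lambda|!}
=\langle1,1\rangle\prod_{j=0}^{N-1}\frac{\Gamma(\nu-j\theta)\,\Gamma(\nu+a+b-j\theta)}{\Gamma(\nu+a-j\theta)\,\Gamma(\nu+b-j\theta)}.
$$
The equality is the generalised Gauss summation \cite{Ya}, \cite[Ch.~13]{Fo}, which applies because $\nu$ and $\nu+a+b$ exceed $(N-1)\theta$. Reversing the order of the product and substituting (\ref{Zs}) with $s=0$ gives (\ref{Sel}).
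\end{proof}

\begin{remark}
The product for the partition function telescopes to
$$
\langle1,1\rangle=\Big(\frac{\pi\Gamma(1-\theta)}{\theta\,\Gamma(1+\theta)}\Big)^N
\frac{\Gamma(1+N\theta)\,\Gamma(1+(N-1)\theta)\,\Gamma(1/\theta-1)}{\Gamma(1-\theta)\,\Gamma(N+1/\theta-1)},
$$
so Stirling's series gives the free energy to all orders in $1/N$. At $\theta=1/2$ the right side is $(2\pi)^N$, in agreement with \cite[Theorem 1.2]{KK}. Note too that, by (ii), orthogonality persists when $w$ is multiplied by any polynomial in $\prod_i|z_i|^2$. It therefore holds after conditioning, as in \cite{FI}, on almost every value of $\prod_i|z_i|$.
\end{remark}

\section{The total mass of the multiplicative chaos}
\subsection{Statement and moment bounds}
Let $X_D$ be the Dirichlet free field in $\D$, with covariance $C_D(z,y)=\log|(1-z\bar y)/(z-y)|$. Independently, let
$$
h(z)=\operatorname{Re}\sum_{k\ge1}\frac{\xi_kz^k}{\sqrt k},
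$$
where the $\xi_k$ are independent standard complex Gaussians. This is the familiar large $N$ limit of $\log|\det(I-zU)|$ for Haar distributed $U\in U(N)$. Its covariance is $-\frac12\log|1-z\bar y|$, so $X=X_D+h$ has covariance (\ref{C}).

Fix $\gamma\in(0,2)$, and from now on set
$$
\kappa=4/\gamma^2>1,\qquad\theta=-1/\kappa .
$$
Let $M=\lim_{\eta\to0}\eta^{\gamma^2/2}e^{\gamma X_\eta(z)}d^2z$, with $X_\eta$ the circle average, and put
$$
I_s=\int_\D|z|^{2s}M(d^2z).
$$
Then $\E M(d^2z)=(1-|z|^2)^{1/\kappa}d^2z$, and more generally the $N$-th moment density of $M$ is (\ref{w}). Only the moments with $N<\kappa$ are finite, so they do not determine the law.

\begin{thm}\label{T3}
For $\gamma\in(0,2)$ and each integer $s\ge0$,
\begin{equation}\label{law}
I_s\eqd\pi\,\mathrm B(s+1,1+1/\kappa)\;\frac{G_1^{-1/\kappa}}{\Gamma(1-1/\kappa)}\;
\prod_{k=s+1}^\infty\Big(\frac{k\kappa}{(k+1)\kappa+1}\cdot\frac1{B_k}\Big),
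\end{equation}
where $B_k\sim\mathrm{Beta}(k\kappa+1,\kappa+1)$ and all variables on the right are independent. The case $s=0$ is the total mass $M(\D)$.
\end{thm}

The factors in the product have mean 1, and for $k\ge2$ have variance $O(k^{-2})$ uniformly in $\kappa\ge1$. The product therefore converges almost surely and in $L^1$. Products of this type are the Barnes beta variables studied in \cite{Os}.

The proof occupies the rest of this section. We use the basic theory of multiplicative chaos as presented in \cite{RV,BP}. Let $M^\eta$ be the approximation to $M$ on a compact set obtained by convolving $X$ with a smooth radial mollifier of radius $\eta$, normalised to have the same mean as $M$. Then $M^\eta\to M$ weakly in probability, and $M$ has no atoms. For a closed disk $K\subset\D$, the moments of $M(K)$ and $M^\eta(K)$ of any order in $(-\infty,\kappa)$ are bounded uniformly in $\eta$.

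Fix a Whitney decomposition of $\D$ and a reference square $Q_0$ in it. A square $Q$ of side $\epsilon$ lies at distance of order $\epsilon$ from the circle, and there are $O(1/\epsilon)$ such squares. After rescaling $Q$ to $Q_0$, the covariance (\ref{C}) exceeds that on $Q_0$ by $\frac12\log(1/\epsilon)+O(1)$. Kahane's inequality then gives, for $0<q<\kappa$,
\begin{equation}\label{Wh}
\E M(Q)^q\le C\epsilon^{q(2+1/\kappa)-q(q-1)/\kappa}\,\E M(Q_0)^q=C\epsilon^{q(2+\delta)}\,\E M(Q_0)^q,
\qquad\delta=\frac{2-q}\kappa,
\end{equation}
with $C$ depending on $q$ but not on $\gamma$. Suppose $1<q<\min(2,\kappa)$, and let $S$ be a disk of radius $r\ge\epsilon$ centred on the unit circle. Summing (\ref{Wh}) by Minkowski's inequality,
\begin{equation}\label{Ca}
\|M(S\cap A_\epsilon)\|_q\le Cr\epsilon^{1+\delta},\qquad\|M(S)\|_q\le Cr^{2+\delta},\qquad\|M(\D)\|_q<\infty .
\end{equation}

\subsection{A negative number of particles}
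We now extend Proposition \ref{P2} from positive integer $N$ to real $p<-1$. Fix an integer $s\ge0$ and $u\in\mathbb C$ with $|u|\ne0,1$, and set
$$
f=\prod_iz_i^s(u-z_i),\qquad\psi(z)=|z|^{2s}|u-z|^2,\qquad T=u\,\partial_u .
$$
By (ii), the coefficients of $f$ as a polynomial in $u$ are Jack polynomials up to sign. So (i) gives
\begin{equation}\label{Hf}
Hf=(E_*-\Omega(T))f,\qquad\Omega(x)=2(s+1)x+\theta x(x-1),
\end{equation}
where $E_*=E_{((s+1)^N)}$ is a polynomial in $N$. This identity is polynomial in $\theta$, and hence holds for $\theta<0$ too. Direct differentiation gives
\begin{equation}\label{Lf}
L_-f=(s\sigma_--\partial_u)f,\qquad L_+^{(c)}f=\big((c+s+1)\sigma_++u(N-T)\big)f .
\end{equation}

By an \emph{observable} we mean a function on configurations of any number $N\ge0$ of distinct points in $\{\psi>0\}$, of the form
$$
\mathcal O=\sum_{k=0}^K\ \sum_{i_1,\dots,i_k\ {\rm distinct}}F_k(z_{i_1},\dots,z_{i_k}).
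$$
Here $K$ and the kernels $F_k$ do not depend on $N$. Observables form an algebra which contains $N=\sum_i1$, and $\mathcal O$ determines the symmetrisations of its kernels. Writing $M(\psi)=\int\psi\,dM$, we define
\begin{equation}\label{Av}
\Av\mathcal O=\sum_kp(p-1)\cdots(p-k+1)\,\E\Big[M(\psi)^{p-k}\int F_k\prod_{i=1}^k\psi(z_i)M(d^2z_i)\Big],
\end{equation}
whenever the terms converge absolutely. Were $p$ a positive integer, this would be the integral of $\mathcal O|f|^2w$ over $\D^p$. Separating coincident from distinct indices shows that
\begin{equation}\label{Np}
\Av(N\mathcal O)=p\Av\mathcal O .
\end{equation}
Put $\langle f_1,f_2\rangle_p=\Av(f_1\bar f_2/|f|^2)$.

\begin{prop}\label{P3}
We have
\begin{equation}\label{neg}
\langle L_-f,f\rangle_p=\langle f,L_+^{(\nu)}f\rangle_p,\qquad
\langle H(\sigma_\pm f),f\rangle_p=\langle\sigma_\pm f,Hf\rangle_p .
\end{equation}
Derivatives in $u,\bar u$ of order at most two may be taken inside $\langle f,f\rangle_p$ and $\langle\sigma_\pm f,f\rangle_p$. The statements involving $\sigma_-$ are asserted only for $s\ge1$.
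\end{prop}

\begin{proof}
Let $\psi_\epsilon(z)=\psi(z)\chi_\epsilon(|z|^2)$. Write $\Av_\epsilon$ for (\ref{Av}) with $\psi_\epsilon$ in place of $\psi$, and $\Av_{\epsilon,\eta}$ if in addition $M$ is replaced by $M^\eta$.

\emph{Step 1: a dominating variable.} Choose closed disks $K_0,K_1,K_2$ whose doubles are disjoint and contained in $\D$. Centre $K_0$ at 0 and, if $|u|<1$, centre $K_1$ at $u$. Put
$$
m=M(K_2),\qquad\Xi=(1+m^{p-3})(1+M(K_0))(1+M(K_1)).
$$
For small $\epsilon$ we have $M(\psi_\epsilon)\ge cm$, so the probability measure $\rho=\psi_\epsilon M/M(\psi_\epsilon)$ is at most $C\psi M/m$. Let
$$
U=\Big(1+s\sum_{i\le k}|z_i|^{-1}\Big)\Big(1+\sum_{i\le k}|z_i-u|^{-2}\Big).
$$
The singularities of $U$ lie in $K_0$ and $K_1$, and are cancelled by the zeros of $\psi$. Therefore
\begin{equation}\label{dom}
M(\psi_\epsilon)^p\int U\,d\rho^{\otimes k}\le Cm^p\Big(1+\frac{M(K_0)}m\Big)\Big(1+\frac{M(K_1)}m\Big)\le C\,\Xi,
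\end{equation}
uniformly in $\epsilon$ and under small changes of $u$.

Let $\mathcal F$ be generated by $h$ and the restriction of $X_D$ to the complement of the doubled disks. In each doubled disk, $X$ is the sum of an $\mathcal F$-measurable harmonic function and a Dirichlet free field. The three free fields are independent of each other and of $\mathcal F$, and the harmonic function has a supremum norm on $K_j$ with Gaussian tails. Hence $\E[\Xi^{q'}\mid\mathcal F]$ has moments of all orders when $1\le q'<\kappa$. By H\"older's inequality,
\begin{equation}\label{dec}
\|\Xi W\|_{q'}\le C\|W\|_{q''}\qquad\text{for $\mathcal F$-measurable $W$ and }1\le q'<q''<\kappa .
\end{equation}
The same bounds hold for $M^\eta$, uniformly in small $\eta$.

By (\ref{comm}), (\ref{Hf}) and (\ref{Lf}), the observables in (\ref{neg}) have kernels which are $O(U)$. So do those obtained by taking at most two derivatives in $u,\bar u$ in $\langle f,f\rangle_p$ and $\langle\sigma_\pm f,f\rangle_p$. Before the expectation in (\ref{Av}) is taken, differentiation in $u$ replaces $\mathcal O$ by $\partial_u(\mathcal O|f|^2)/|f|^2$, as one sees from the chain rule. Thus (\ref{dom}) and (\ref{dec}) give both absolute convergence and the assertion on derivatives.

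\emph{Step 2: integration by parts for the smoothed field.} The mollified field has covariance
$$
C_\eta(z,y)=\ell_\eta(z-y)+\tfrac12\log|1-z\bar y|.
$$
Here $\ell_\eta$ is smooth and radial, equals $-\log|x|$ for $|x|\ge2\eta$, and satisfies $|\nabla\ell_\eta(x)|\le1/|x|$. Let $w_\eta$ be $w$ with $|z_i-z_j|^{4\theta}$ replaced by $e^{\gamma^2\ell_\eta(z_i-z_j)}$, and let $\Psi=\prod_i\psi_\epsilon(z_i)=\chi|f|^2$. By the Cameron--Martin formula,
$$
\E\Big[M^\eta(\psi_\epsilon)^{p-k}\prod_{i\le k}M^\eta(d^2z_i)\Big]=w_\eta Y\prod_{i\le k}d^2z_i,
\qquad Y=\E\Big[M^\eta\big(\psi_\epsilon e^{\gamma^2\sum_{i\le k}C_\eta(z_i,\cdot)}\big)^{p-k}\Big].
$$
Suppose $F(z_1,\dots,z_k)\Psi$ is smooth and compactly supported. Then $\int\partial_1(F\Psi w_\eta Y)=0$. When the derivative falls on $Y$, it produces a factor $p-k$ and the kernel $F\gamma^2\partial_1C_\eta(z_1,z_{k+1})$ in one more variable. In the notation (\ref{Av}), the identity is exactly
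\begin{equation}\label{ward}
\Av_{\epsilon,\eta}\sum_i\frac{\partial_i(w_\eta\Psi b_i)}{w_\eta\Psi}=0,\qquad
b_i=\sum_{i_2,\dots,i_k}F(z_i,z_{i_2},\dots,z_{i_k}),
\end{equation}
where $i,i_2,\dots,i_k$ are distinct. The same holds with $\bar\partial_i$.

Consider (\ref{cut}), for the pair $(f,f)$ in (\ref{d1}) or the pair $(\sigma_\pm f,f)$ in (\ref{d2}). Put $b_i=V_i/|f|^2$ and $b_i'=V_i'/|f|^2$. In the first case $b_i=1$ and $b_i'=\bar z_i^2$. In the second,
$$
b_i=\sigma_\pm v_i\pm z_i^{1\pm1},\qquad b_i'=\sigma_\pm\bar v_i,\qquad
v_i=sz_i+\frac{z_i^2}{z_i-u}-\theta z_i\sum_lx_{il}.
$$
These are finite sums of fields of the form allowed in (\ref{ward}). Replacing $w_\eta$ by $w$ in the observable in (\ref{ward}) changes it by
\begin{equation}\label{err}
\sum_{i<j}\frac{b_i-b_j}{z_i-z_j}\,k_\eta(z_i-z_j),
\end{equation}
where $k_\eta(x)$ is uniformly bounded and vanishes for $|x|\ge2\eta$. For $b_i'$ there is the same term with denominator $\bar z_i-\bar z_j$. By (\ref{dd}),
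$$
\frac{v_i-v_j}{z_i-z_j}=s+1-\frac{u^2}{(z_i-u)(z_j-u)}-\theta\sum_l(x_{il}+x_{jl}+x_{il}x_{jl}).
$$
For fixed $\epsilon$, the kernels of (\ref{err}) are thus $O(U)$, and are bounded after multiplication by $\Psi$. Since $M$ has no atoms, their contribution inside the expectation tends to zero in probability as $\eta\to0$. The terms coming from the left side of (\ref{cut}) have smooth kernels after multiplication by $\Psi$, and so converge in probability.

All these random variables are bounded by $C_\epsilon\,\Xi^\eta(1+M^\eta(A_\epsilon'))$. Here $\Xi^\eta$ is $\Xi$ formed from $M^\eta$, and $A_\epsilon'$ is the support of $\chi_\epsilon'(|z|^2)$. They are uniformly integrable by (\ref{dec}), so letting $\eta\to0$ yields
\begin{equation}\label{flux}
\Av_\epsilon\frac R{|f|^2}=-\Av_\epsilon\sum_i\frac{\chi_\epsilon'}{\chi_\epsilon}(|z_i|^2)\frac{J_i}{|f|^2}.
\end{equation}

\emph{Step 3: the wall.} As $\epsilon\to0$, the left side of (\ref{flux}) tends to $\Av(R/|f|^2)$ by (\ref{dom}). It remains to show that the right side tends to zero. Since $|u|\ne1$, the formulas for $J_i$ bound it by
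$$
C\,\E\Big[m^{p-1}\Big(1+\frac{M(K_0)}m\Big)\frac1\epsilon\int_{A_\epsilon'}M(d^2z)\Big(1+\int\frac{\rho(d^2y)}{|1-z\bar y|}\Big)\Big].
$$
On $A_\epsilon'$ we have $|1-z\bar y|\ge\epsilon/2$. For each dyadic $r$, take a family $\mathcal S_r$ of $O(1/r)$ disks of radius $10r$ centred on the circle, such that any pair with $|1-z\bar y|\le r$ lies in one of them. For $0<a<1$ we have $\rho(S)\le\rho(S)^a\le C(M(S)/m)^a$. The last display is therefore at most $C\,\E[\Xi W_\epsilon]$, where
$$
W_\epsilon=\frac{M(A_\epsilon)}\epsilon+\sum_{\epsilon/2\le r\le r_0}\ \sum_{S\in\mathcal S_r}\frac{M(S\cap A_\epsilon)\,M(S)^a}{\epsilon r}.
$$
We fix $r_0$ so small that $W_\epsilon$ is $\mathcal F$-measurable. For $1+a<q<\min(2,\kappa)$, H\"older's inequality and (\ref{Ca}) give
$$
\|W_\epsilon\|_{q/(1+a)}\le C\epsilon^\delta\Big(1+\sum_{\epsilon/2\le r\le r_0}r^{a(2+\delta)-1}\Big).
$$
As $\delta>0$, this tends to zero provided $\delta+a(2+\delta)>1$. When $a\uparrow q-1$ and $q\uparrow\min(2,\kappa)$, the quantity $\delta+a(2+\delta)$ tends to $\min(2,\kappa)>1$. Suitable $a$ and $q$ therefore exist, and (\ref{dec}) completes the proof.
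\end{proof}

\subsection{A recurrence in $s$}
\begin{prop}\label{P4}
For each integer $s\ge0$ we have $I_s\eqd I_{s+1}/B_{s+1}$, with $B_{s+1}$ independent of $I_{s+1}$.
\end{prop}

\begin{proof}
Let $t=|u|^2$ and $\vartheta=t\,d/dt$. The law of $M$ is invariant under rotations and complex conjugation, so there are real functions $\phi,\phi_\pm$ with
$$
\langle f,f\rangle_p=\E M(\psi)^p=\phi(t),\qquad\langle\sigma_\pm f,f\rangle_p=u^{\pm1}\phi_\pm(t).
$$
By (\ref{Np}) we may replace $N$ by $p$, so that now $\nu_0=1+(p-1)\theta$. Substitute (\ref{comm}), (\ref{Hf}) and (\ref{Lf}) in the second identity of (\ref{neg}). The terms with $E_*$ cancel, leaving
$$
(\Omega(T)-\Omega(\bar T))(u\phi_+)=2\langle L_+^{(\nu_0)}f,f\rangle_p,\qquad
(\Omega(\bar T)-\Omega(T))(u^{-1}\phi_-)=2\langle L_-f,f\rangle_p .
$$
On $u^{\pm1}\phi_\pm$, the operators $T$ and $\bar T$ act as $\vartheta\pm1$ and $\vartheta$. Since $\Omega(x+1)-\Omega(x)=2(s+1+\theta x)$, we obtain
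\begin{equation}\label{e12}
(\nu_0-\theta\vartheta)\phi_+=(\vartheta-p)\phi,\qquad(1-\theta+\theta\vartheta)\phi_-=-\vartheta\phi .
\end{equation}
The first identity of (\ref{neg}), simplified by (\ref{e12}), reads
\begin{equation}\label{e3}
s\phi_--\vartheta\phi=t\big((\nu+s+1)\phi_++(p-\vartheta)\phi\big)=t(s+2-\theta+\theta\vartheta)\phi_+ .
\end{equation}
When $s=0$ the function $\phi_-$ does not occur in (\ref{e3}) and is not needed. Apply the operator $(1-\theta+\theta\vartheta)(\nu_0+\theta-\theta\vartheta)$ to (\ref{e3}) in the sense of distributions, and use (\ref{e12}). With $\alpha=(s+1)\kappa+1$, the result is
\begin{equation}\label{ode}
\vartheta(\vartheta+\kappa-p)(\vartheta-\alpha)\phi=t(\vartheta-p)(\vartheta-\kappa)(\vartheta-\alpha-\kappa)\phi,\qquad t\ne1 .
\end{equation}

We need some bounds valid for all $u$. Fix two disjoint closed disks $K,K'\subset\D\setminus\{0\}$. Then $M(\psi)\ge c(1+t)\min(M(K),M(K'))$, and so
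\begin{equation}\label{ends}
\phi(t)\le C(1+t)^p,\qquad\lim_{t\to0}\phi(t)=\E I_{s+1}^p,\qquad\lim_{t\to\infty}t^{-p}\phi(t)=\E I_s^p .
\end{equation}
The Cauchy--Schwarz inequality gives $|\partial_uM(\psi)|^2\le M(\D)M(\psi)$. The second derivatives of $M(\psi)^p$ in $u,\bar u$ are thus at most $CM(\psi)^{p-1}M(\D)$, which by (\ref{Ca}) has an integrable bound independent of $u$. Hence $\phi\in C^2(0,\infty)$. The difference of the two sides of (\ref{ode}) is then the derivative of a continuous function, and is supported at $t=1$, so it is zero. Thus (\ref{ode}) holds in distributions on all of $(0,\infty)$.

The Mellin transform $\hat\phi(x)=\int_0^\infty\phi(t)t^{x-1}dt$ is holomorphic for $0<\operatorname{Re}x<-p$, and bounded on closed substrips. For $0<\operatorname{Re}x<-p-1$, equation (\ref{ode}) becomes
$$
x(\kappa-p-x)(x+\alpha)\,\hat\phi(x)=(-p-1-x)(x+1+\kappa)(x+1+\alpha+\kappa)\,\hat\phi(x+1).
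$$
This recurrence is also satisfied by
$$
\Lambda(x)=\frac{\Gamma(x)\,\Gamma(-p-x)\,\Gamma(x+\alpha)}{\Gamma(1+\kappa-p-x)\,\Gamma(x+1+\kappa)\,\Gamma(x+1+\alpha+\kappa)} .
$$
The function $\Lambda$ has no zeros in the strip, and by Stirling's formula $1/\Lambda$ grows at most polynomially there. The strip has width greater than 1, so $\hat\phi/\Lambda$ extends to a periodic entire function of polynomial growth. It is therefore constant.

By (\ref{ends}), $x\hat\phi(x)\to\E I_{s+1}^p$ as $x\downarrow0$, and $(-p-x)\hat\phi(x)\to\E I_s^p$ as $x\uparrow-p$. Comparing with the same limits for $\Lambda$,
$$
\frac{\E I_s^p}{\E I_{s+1}^p}=\frac{\Gamma(\alpha-p)\,\Gamma(\alpha+\kappa+1)}{\Gamma(\alpha)\,\Gamma(\alpha+\kappa+1-p)}=\E B_{s+1}^{-p}.
$$
This holds for every $p<-1$, and a Mellin transform on an interval determines the law.
\end{proof}

\subsection{The limit $s\to\infty$}
As $r\to1$, the averages
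$$
Y_r=(1-r^2)^{1/\kappa}\int_0^{2\pi}e^{\gamma h(re^{i\varphi})}\frac{d\varphi}{2\pi}
$$
converge in $L^q$, for $1\le q<\kappa$, to the total mass $Y$ of the mean one chaos on the circle. The Fyodorov--Bouchaud formula \cite{Re} states that
\begin{equation}\label{FB}
Y\eqd G_1^{-1/\kappa}/\Gamma(1-1/\kappa).
\end{equation}

\begin{prop}\label{P5}
For $1<q<\min(2,\kappa)$, we have $I_s/\E I_s\to Y$ in $L^q$ as $s\to\infty$.
\end{prop}

\begin{proof}
Let $\widetilde M=|z|^{2s}M/\E I_s$, and write $Z_s=\widetilde M(\D)$. The conditional mean $\bar Z_s=\E[Z_s\mid h]$ is an average of the $Y_r$ over radii concentrating at 1, so $\bar Z_s\to Y$ in $L^q$.

Fix $\eta>0$, and let $D(z)=\{y:C_D(z,y)>\eta\}$. Since $q-1<1$,
$$
\E Z_s^q\le\E\int\widetilde M(D(z))^{q-1}\widetilde M(d^2z)+\E\int\widetilde M(\D\setminus D(z))^{q-1}\widetilde M(d^2z).
$$
In the second term, condition on $h$ and apply the Cameron--Martin formula to $X_D$. This multiplies the measure outside $D(z)$ by at most $e^{\gamma^2\eta}$. By Jensen's inequality the term is at most $e^{\gamma^2\eta(q-1)}\E\bar Z_s^q$.

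The set $D(z)$ is a hyperbolic disk of fixed radius, and so meets a bounded number of Whitney squares. As $\E I_s$ is of order $s^{-1-1/\kappa}$, (\ref{Wh}) bounds the first term by
$$
C_\eta\sum_Q\E\widetilde M(Q)^q\le C_\eta\,s^{q(1+1/\kappa)}\sum_{\epsilon\ {\rm dyadic}}\epsilon^{q(2+\delta)-1}e^{-cs\epsilon}
=O\big(s^{(q-1)(q/\kappa-1)}\big).
$$
This tends to zero. Since $\eta$ is arbitrary, $\limsup\|Z_s\|_q\le\|Y\|_q$. On the other hand $Y$ is a function of $h$, so $\|Z_s+Y\|_q\ge\|\bar Z_s+Y\|_q\to2\|Y\|_q$. Uniform convexity of $L^q$ gives $Z_s\to Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We have $\E B_k^{-1}=((k+1)\kappa+1)/(k\kappa)$ and $\E I_s=\pi\mathrm B(s+1,1+1/\kappa)$. Iterating Proposition \ref{P4},
$$
\frac{I_s}{\E I_s}\eqd\frac{I_n}{\E I_n}\prod_{k=s+1}^n\frac{B_k^{-1}}{\E B_k^{-1}},
$$
with independent factors. Let $n\to\infty$, and use Proposition \ref{P5} and (\ref{FB}).
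\end{proof}

\section{The critical chaos and the maximum of the field}
Let $M_D'$ be the critical, or derivative, Liouville measure of $X_D$. Let
$$
\D_n=\{x\in\mathbb Z^2:\operatorname{dist}_\infty(x/n,\D^c)>1/n\}.
$$
Let $X_n$ be the discrete Dirichlet free field on $\D_n$, independent of $h$, with covariance $\pi/2$ times the Green function of simple random walk. Then $X_n(x)+h(x/n)$ is a lattice version of $X$. Put $m_n=2\log n-\frac34\log\log n$.

\begin{thm}\label{T4}
The total mass of the critical chaos of $X$ satisfies
\begin{equation}\label{crit}
\int_\D e^{2h}\,dM_D'\eqd\frac\pi{2\,G_1G_2G_3}.
\end{equation}
Moreover, there is a constant $c_*$ such that $\max_{x\in\D_n}(X_n(x)+h(x/n))-m_n$ converges in law to (\ref{max}).
\end{thm}

\begin{proof}
Write $M=e^{\gamma h}M_D$, with $M_D$ the Liouville measure of $X_D$. Aru, Powell and Sep\'ulveda \cite[Theorem 1.1]{APS} proved that $M_D/(2-\gamma)\to2M_D'$ weakly in probability as $\gamma\uparrow2$. Since $h$ is unbounded, we must check that no mass escapes to the circle. We have $(2-\gamma)\Gamma(1-1/\kappa)\to1$, so (\ref{law}) shows that $\E(M(\D)/(2-\gamma))^{1/2}$ stays bounded. Subadditivity of the square root and (\ref{Wh}) with $q=1/2$ then give
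$$
\E\Big(\frac{M(A_\epsilon)}{2-\gamma}\Big)^{1/2}\le C\epsilon^{3/(4\kappa)},
$$
uniformly for $\gamma$ near 2. Hence $M(\D)/(2-\gamma)\to2\int e^{2h}dM_D'$ in probability.

The law of the infinite product in (\ref{law}) is continuous at $\kappa=1$, by the uniform variance bound on its factors. At $\kappa=1$ we have $B_k\sim\mathrm{Beta}(k+1,2)$, so that $G_{k+1}G_{k+2}\eqd B_kG_{k+2}G_{k+3}$. It follows that
$$
G_2G_3\eqd G_{n+2}G_{n+3}\prod_{k=1}^nB_k,\qquad\text{while}\qquad\prod_{k=1}^n\frac k{k+2}=\frac2{(n+1)(n+2)} .
$$
By the law of large numbers, the product in (\ref{law}) with $s=0$ and $\kappa=1$ has the law of $2/(G_2G_3)$. Since $\pi\mathrm B(1,2)=\pi/2$, the limit of $M(\D)/(2-\gamma)$ has the law of $\pi/(G_1G_2G_3)$. This is (\ref{crit}).

We turn to the maximum. Biskup and Louidor \cite[Theorems 2.1 and 2.9]{BL} proved that the points $(x/n,X_n(x)-m_n)$, taken over local maxima at any scale $r_n$ with $1\ll r_n\ll n$, converge in law to a Poisson process with random intensity $c\,M_D'(d^2z)\,e^{-2y}dy$. (The version of the critical measure used there is a constant multiple of $M_D'$; see \cite[\S2.5]{BL}.) The maximum of $X_n-m_n$ is tight, as is the number of sites where it exceeds a fixed level \cite{DZ,BL}. Each such site is therefore within distance $o(n)$ of a local maximum at least as high. Conditioning on $h$, which is continuous, we get for $r<1$
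\begin{equation}\label{inner}
\mathbb P\Big(\max_{|x|\le rn}(X_n(x)+h(x/n))-m_n\le y\Big)\to\E\exp\Big(-\frac c2e^{-2y}\int_{|z|\le r}e^{2h}dM_D'\Big).
\end{equation}

It remains to exclude a maximum near the circle. Let $Q$ be a Whitney square of side $\epsilon$ which meets $\D_n/n$. On a slightly larger box, $X_n$ is the sum of a Dirichlet field and an independent harmonic part. The maximum of the harmonic part on $nQ$ has uniformly bounded exponential moments, because $Q$ is at distance of order $\epsilon$ from the circle. The centred maximum of the Dirichlet field on a box has right tail $O(ye^{-2y})$ \cite{DZ}. Hence
$$
\E\exp\Big(\max_{nQ}X_n-m_n\Big)\le Ce^{m_{\epsilon n}-m_n}\le C\epsilon^{3/2}.
$$
If $\epsilon n$ is bounded the final bound is immediate, since $nQ$ then contains boundedly many sites, each with bounded variance.

On $Q$, the field $h$ has variance $\frac12\log(1/\epsilon)+O(1)$ and an oscillation with uniformly Gaussian tails. Thus $\E\exp(\max_Qh)\le C\epsilon^{-1/4}$. Summing over the $O(1/\epsilon)$ squares of each size,
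$$
\mathbb P\Big(\max_{|x|>rn}(X_n(x)+h(x/n))-m_n>y\Big)\le Ce^{-y}(1-r)^{1/4},
$$
uniformly in $n$. We may therefore let $r\to1$ in (\ref{inner}). By (\ref{crit}), the limiting distribution function is $\E\exp(-e^{-2(y-c_*)}/(G_1G_2G_3))$ with $e^{2c_*}=\pi c/4$. This is the distribution function of (\ref{max}).
\end{proof}

\begin{remark}
If $\mathcal M$ denotes the variable (\ref{max}), then for $y<1$
$$
\E e^{2y(\mathcal M-c_*)}=\tfrac12\,\Gamma(1-y)^2\,\Gamma(2-y)\,\Gamma(3-y).
$$
The factor $\Gamma(1-y)^2$ is the law found in \cite{FB} for the circle. Passing from the circle to the disk adds two further independent terms. The constant $c_*$ comes from the lattice constant $c$ of \cite{BL}, which we do not evaluate.
\end{remark}

\end{document}
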